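\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\tcbuselibrary{breakable}
\usepackage[colorlinks=true,allcolors=blue!50!black]{hyperref}

\newtcolorbox[auto counter,number within=section]{construction}[2]{breakable,
  sharp corners,colback=white,colframe=black!60,fonttitle=\bfseries,
  title={Construction \thetcbcounter\enspace #1},label={#2}}
\newcommand{\cpart}[1]{\par\smallskip\noindent\textbf{#1.}\ }

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
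\newcommand{\KK}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sr}{\operatorname{rank}_{\pm}}
\newcommand{\rk}{\operatorname{rank}_2}
\newcommand{\Hin}{H_\infty}
\newcommand{\eps}{\varepsilon}

\title{Explicit Matrices with Sign Rank Beyond $\sqrt N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct explicit $N\times N$ sign matrices of sign rank at least $N^{1/2+c}$, for a constant $c>0$. To our knowledge, the best previous bound for an explicit matrix was $\sqrt N$ (Forster 2002). Our matrices have the form $(-1)^{f(x+y)}$ with $f:\F_2^n\to\F_2$ and $N=2^n$, and they are computed in time polynomial in $N$. Consequently $f$ needs $2^{(1/2+c)n}$ terms as a threshold of parities, which exceeds Bruck's bound of $2^{n/2}$ from 1990.

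The proof has two parts. First, we show that a matrix whose spectral norm and sign rank are both close to $\sqrt N$ must contain a biased rectangle with sides close to $\sqrt N$. Second, we adapt the rank hierarchy in Li's recent sumset extractor, to get a function that has no such rectangle and also has a nearly flat Fourier spectrum.

A separate construction over prime fields gives a numerical exponent: for every large prime $p$, the matrix $\sgn\cos(2\pi(x+y)^3/p)$ has sign rank at least $p^{0.502}$.
\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{sign rank} of a matrix measures how many dimensions are needed to realize its pattern of signs by points and halfspaces. It characterizes unbounded-error communication complexity, it is the dimension needed to learn a concept class with linear classifiers, and it gives lower bounds for depth-two threshold circuits.

\begin{definition}
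The sign rank $\sr(S)$ of $S\in\{\pm1\}^{N\times N}$ is the least rank of a real matrix $M$ with $S_{xy}M_{xy}>0$ for all $x,y$. A family of matrices is \emph{explicit} if a deterministic algorithm prints its $N\times N$ member in time polynomial in $N$.
\end{definition}

This paper is about how large the sign rank of an explicit matrix can be. We first recall what is known about this question and two related ones.

\paragraph{Sign rank.}
Paturi and Simon~\cite{PS86} showed that the unbounded-error communication complexity of $S$ is $\log\sr(S)$, up to an additive constant. Alon, Frankl and R\"odl~\cite{AFR85} proved by counting that almost all sign matrices have sign rank $\Omega(N)$. For explicit matrices only logarithmic bounds were available until Forster~\cite{For02} proved
\begin{equation}\label{eq:forster}
 \sr(S)\ge N/\|S\|,
\end{equation}
where $\|S\|$ is the spectral norm. This gives $\sqrt N$ for Hadamard matrices. It cannot give more, since $\|S\|\ge\sqrt N$ for every sign matrix. Later versions of the bound~\cite{FKLMSS01,LMSS07,RS10} apply to many more matrices, but have not produced a larger explicit value. We refer to~\cite{AMY16,HHPTZ22} for the known methods and their limits. As far as we know, it has remained open to find an explicit family of sign rank $\omega(\sqrt N)$.

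\paragraph{Thresholds of parities.}
The \emph{threshold density} of $f:\F_2^n\to\F_2$ is the least number of characters $(-1)^{\xi\cdot z}$ that have a real linear combination with the strict sign of $(-1)^{f(z)}$ at every $z$. Almost all functions have density $\Omega(2^n)$; see~\cite{OS08}. Bruck~\cite{Bru90} proved that the density is at least the inverse of the largest Fourier coefficient. This gives $2^{n/2}$ for bent functions, and Parseval's identity prevents it from giving more. We know of no larger bound for an explicit function.

\paragraph{Two-source and sumset extractors.}
A two-source extractor with one output bit is a sign matrix in which all large rectangles are nearly balanced. Here too the spectral norm stops being useful at $\sqrt N$, that is, at entropy rate $1/2$~\cite{CG88}. Bourgain~\cite{Bou05} was the first to pass this rate. Li~\cite{Li26} recently reached every constant rate with exponentially small error. He did so even for \emph{sumset} extractors, whose matrices have the form $(-1)^{f(x+y)}$. His method arranges a constant number of algebraic blocks so that each one has larger $\F_2$-rank, on every large rectangle, than all earlier blocks together.

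We show that progress past the square root for extractors can be transferred to the first two problems.

\subsection{Our results}

For $f:\F_2^n\to\F_2$, let $S_f$ be the matrix $((-1)^{f(x+y)})_{x,y\in\F_2^n}$, and let $N=2^n$. Our main result is the following.

\begin{theorem}\label{thm:main}
For every constant $0<\delta<1/2$ there are a constant $c>0$ and a deterministic algorithm with the following property. For all sufficiently large $n$, it runs in time polynomial in $N$ and outputs a circuit of size polynomial in $n$ for a function $f:\F_2^n\to\F_2$ with
\[
 \sr(S_f)\ge N^{1/2+c}.
\]
In addition, every submatrix of $S_f$ with at least $N^\delta$ rows and $N^\delta$ columns has sign rank at least $N^c$.
\end{theorem}

\begin{corollary}\label{cor:apps}
For this function $f$:
\begin{enumerate}
\item The threshold density of $f$ is at least $2^{(1/2+c)n}$.
\item The unbounded-error communication complexity of $f(x+y)$ is at least $(1/2+c)n-O(1)$.
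\item Any threshold of symmetric gates that computes $f(x+y)$ has $\Omega(2^{(1/2+c)n}/n)$ gates.
\end{enumerate}
\end{corollary}

The constant $c$ comes from approximate duality, and we have not computed it. Over a prime field, a different construction gives a numerical exponent and a closed formula for the entries. It gives no comparable bound on threshold density.

\begin{theorem}\label{thm:cubic}
For a prime $p>3$, let $S_{xy}=\sgn\cos\bigl(2\pi(x+y)^3/p\bigr)$ for $x,y\in\F_p$. Then
\[
 \sr(S)=\Omega\bigl(p^{1/2+1/486}/\log^{4/3}p\bigr).
\]
In particular, $\sr(S)\ge p^{0.502}$ for all sufficiently large $p$.
\end{theorem}

Both theorems rest on a refinement of Forster's inequality. Let $\Lambda_K(S)$ be the largest spectral norm of a submatrix of $S$ with at most $K$ rows and at most $K$ columns.

\begin{theorem}\label{thm:criterion}
Let $S\in\{\pm1\}^{N\times N}$ have sign rank $d$. For every integer $K\ge64\,d\,\|S\|^2/N$,
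\[
 d\ge\frac{N}{32\sqrt{\|S\|\,\Lambda_K(S)}}.
\]
\end{theorem}

\begin{remark}
Since $\Lambda_K(S)\le\|S\|$, this contains \eqref{eq:forster} up to a constant factor. Our gains over $\sqrt N$ are polynomial but small, and explicit sign rank $N^{1-o(1)}$ remains open. Theorem~\ref{thm:criterion} alone cannot give more than $O(N^{3/5})$, because $\Lambda_K(S)\ge\sqrt{\min\{K,N\}}$.
\end{remark}

\subsection{Overview of the techniques}

\paragraph{When Forster's bound is nearly tight.}
Suppose that $\|S\|\approx\sqrt N$ and that $M$ has rank $d$ and the signs of $S$. Rescale $M$ so that all its rows and columns are unit vectors. The sum of the absolute values of its entries equals $\langle S,M\rangle$, which is at most about $N\sqrt d$. So a typical row has $\ell_1$ norm about $\sqrt d$ or less, and behaves like a vector with at most $d$ nonzero entries. The same holds for columns.

On the other hand, low rank makes $\tr((MM^{\mathsf T})^2)$ large. This trace is a sum over four-cycles. Fix one entry $(x,y)$ of a cycle. The opposite entry then ranges over the support of column $y$ times the support of row $x$, a rectangle with sides about $d$. Hence $M$ has large total absolute value on some such rectangle. Since $M$ has the signs of $S$, the corresponding submatrix of $S$ has large norm. If $d\approx\sqrt N$, this says that $S$ is a poor extractor at entropy rate $1/2$.

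It therefore suffices to find one matrix that has spectral norm $N^{1/2+\eps}$ and extracts below rate $1/2$ with error $N^{-\eta}$, where $\eps$ is much smaller than $\eta$.

\paragraph{Getting both properties at once.}
For $S_f$, we need a sumset extractor whose Fourier coefficients are all close to the minimum possible size $N^{-1/2}$. The extractor of~\cite{Li26} has no such guarantee. Adding a generic $2t$-wise independent function would flatten its spectrum, with $\eps=1/(2t)$. However, the added function could cancel the extractor. If we strengthen the extractor to withstand it, then $\eta$ depends on $t$ and may fall below $\eps$.

We avoid this circularity by adding a \emph{quadratic} polynomial $q$. For every function $g$ and every constant $\eps>0$, some quadratic $q$ gives $\|S_{g+q}\|\le N^{1/2+\eps}$, and we can find it deterministically. Moreover, the matrix $q(x+y)$ has $\F_2$-rank at most $n+2$, however small $\eps$ is.

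It remains to build $g$ so that no matrix of rank $n+2$ cancels it on a large rectangle. Li's hierarchy is suited to this, since each of its blocks already overcomes all earlier blocks using only a bound on their rank. We reserve the bottom level of the hierarchy for an arbitrary unknown matrix of that rank. Then $g+q$ is nonconstant on every large sumset, for all quadratic $q$ simultaneously. Its matrix has $\F_2$-rank $O(n)$, so approximate duality gives error $N^{-\eta}$ with $\eta$ independent of $q$. We choose $\eps$ last.

\paragraph{Prime fields.}
For the cubic phase, Weil's bound gives the spectral norm. Small rectangles are handled by the H\"older argument behind Bourgain's extractor, together with an energy estimate of Mansfield and Mudgal~\cite{MM24}.

\paragraph{Related work and credit.}
Construction~\ref{con:g} is Li's sumset construction with an enlarged rank budget, and its analysis follows his. The condenser, the bias estimate for one block, and the symmetric polynomial used for merging are all taken from~\cite{Li26}. The passage from low-rank dispersers to extractors is due to Ben-Sasson and Ron-Zewi~\cite{BZ11}. Rescaling before a spectral estimate is Forster's idea, and matrix scaling was used for rank bounds by Barak, Dvir, Wigderson and Yehudayoff~\cite{BDWY11}. Cutting a sorted vector into blocks is standard in sparse recovery~\cite{CRT06}. The moment count for random quadratics is familiar from stabilizer states~\cite{GNW21}. Norms of small submatrices also govern the square-root bottleneck for explicit restricted isometries~\cite{BDFKK11,KM26}, which Satake~\cite{Sat24} relates to extractors. Our contributions are Theorem~\ref{thm:criterion}, the resulting link between extractors and sign rank, and the use of the hierarchy to make room for a flattening term.

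\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} states the results we cite. Section~\ref{sec:criterion} proves Theorem~\ref{thm:criterion} and applies it to dispersers of linear rank. Section~\ref{sec:xor} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:apps}. Section~\ref{sec:prime} proves Theorem~\ref{thm:cubic}.

\section{Preliminaries and common tools}\label{sec:prelim}

\paragraph{Notation and conventions.}
Logarithms are to base two, and $[r]=\{1,\dots,r\}$. The min-entropy of $X$ is $\Hin(X)=-\log\max_x\Pr[X=x]$. Distances between distributions are statistical distances. For a real matrix, $\|M\|_F$ is the Frobenius norm and $\|M\|_*$ is the sum of the singular values. We use the facts that $\langle S,M\rangle\le\|S\|\,\|M\|_*$ and that, if $M$ has rank at most $d$,
\begin{equation}\label{eq:schatten}
 \|M\|_*\le\sqrt d\,\|M\|_F,\qquad \tr\bigl((MM^{\mathsf T})^2\bigr)\ge\|M\|_F^4/d.
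\end{equation}
Both inequalities in \eqref{eq:schatten} are Cauchy--Schwarz for the singular values.

\subsection{Matrix scaling}

\begin{theorem}[Sinkhorn~\cite{Sin64}]\label{thm:sinkhorn}
If $P$ is a square matrix with strictly positive entries, then there are positive numbers $r_x,s_y$ such that the matrix $(r_xP_{xy}s_y)$ has all row and column sums equal to $1$.
\end{theorem}

\subsection{Binary rank and approximate duality}

For an $\F_2$-valued function $T(x,y)$, let $\rk T$ be the rank of its matrix over $\F_2$. This rank is subadditive. It does not increase when $x$ and $y$ are replaced by functions of $x$ and of $y$, respectively.

A function with values in a field $\LL=\F_{2^\ell}$ has \emph{width} at most $w$ over $\LL$ if it is a sum of $w$ products $a(x)b(y)$ of $\LL$-valued functions. Width is subadditive and submultiplicative. Expanding in trace-dual bases shows that a trace to a subfield multiplies width by at most the degree of the extension. In particular, if $W$ has width $w$ over $\LL$ and $\mu\in\LL$, then $\rk\Tr_{\LL/\F_2}(\mu W)\le w\ell$.

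A function $G:\F_2^n\times\F_2^n\to\F_2$ is a \emph{disperser for rate $\rho$} if it is nonconstant on every rectangle $A\times B$ with $|A|,|B|\ge2^{\rho n}$.

\begin{theorem}[Dispersers of linear rank are extractors]\label{thm:upgrade}
For all constants $C>0$ and $0<\rho<\rho'\le1$ there is $\eta>0$ such that the following holds for all large $n$. If $G$ is a disperser for rate $\rho$ and $\rk G\le Cn$, then
\[
 \Bigl|\sum_{x\in A,\,y\in B}(-1)^{G(x,y)}\Bigr|\le2^{-\eta n}|A||B|
 \qquad\text{whenever }|A|,|B|\ge2^{\rho'n}.
\]
\end{theorem}

This was proved in~\cite{BZ11} under the polynomial Freiman--Ruzsa conjecture, which is now a theorem~\cite{GGMT25}. The unconditional form appears in \cite[Theorem~9]{AGMR25} and \cite[Section~2.4]{Li26}.

\subsection{Primitives from Li's sumset extractor}

The next two statements are proved in \cite[Section~3.2]{Li26}. They appear there under the names ``Constant-seed linear strong condenser above half'' and ``Arbitrary mask margin at a fixed rate''.

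\begin{theorem}[Linear condenser]\label{thm:cond}
Fix $\rho,\eps>0$. There are a constant $0<\beta<1/2$ and a constant power of two $Q\ge16$ with the following property. For all large $n$ there are linear maps $L_1,\dots,L_Q:\F_2^n\to\F_2^{m_0}$, with $m_0=\Theta(n)$ and computable in time polynomial in $n$, such that for every $X$ with $\Hin(X)\ge\rho n$, the distance of $L_iX$ from the distributions of min-entropy at least $(1/2+\beta)m_0$ is at most $\eps$ on average over $i\in[Q]$.
\end{theorem}

\begin{theorem}[One block against a low-rank term]\label{thm:block}
Fix $1/2<\alpha<1$ and $\kappa\ge0$. There are an integer $h\ge3$ and $\theta>0$ such that the following holds for all large $m$, with $\KK=\F_{2^m}$. For every nonzero $\mu\in\KK$, every $T:\KK\times\KK\to\F_2$ with $\rk T\le\kappa m$, and all independent $U,V\in\KK$ of min-entropy at least $\alpha m$,
\[
 \Bigl|\E(-1)^{\Tr_{\KK/\F_2}(\mu(U+V)^{2^h-1})+T(U,V)}\Bigr|\le2^{-\theta m}.
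\]
\end{theorem}

Let $\sigma_D$ denote the elementary symmetric polynomial of degree $D$.

\begin{lemma}[Majority identity~\cite{Li26}]\label{lem:majority}
Let $D$ be a power of two, and let $w_1,\dots,w_{2D-1}$ lie in a field of characteristic two. If $D$ of them equal $w$, then $\sigma_D(w_1,\dots,w_{2D-1})=w^D$.
\end{lemma}

\begin{proof}
The left side is the coefficient of $t^D$ in $\prod_i(1+w_it)$. This product equals $1+w^Dt^D$ times a polynomial with constant term $1$ and degree less than $D$.
\end{proof}

\subsection{Two estimates over prime fields}

Write $e_p(z)=e^{2\pi iz/p}$.

\begin{theorem}[Weil~\cite{Wei48}]\label{thm:weil}
For a prime $p>3$ and $a,\xi\in\F_p$ with $a\ne0$, we have $|\sum_{z\in\F_p}e_p(az^3+\xi z)|\le2\sqrt p$.
\end{theorem}

For $A\subseteq\F_p$, let $J(A)$ count the tuples $(x_1,\dots,x_6)\in A^6$ with
\[
 x_1+x_2+x_3=x_4+x_5+x_6,\qquad x_1^2+x_2^2+x_3^2=x_4^2+x_5^2+x_6^2.
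\]

\begin{theorem}[Mansfield and Mudgal~\cite{MM24}]\label{thm:energy}
There are absolute constants $c_0,C_0>0$ such that $J(A)\le C_0|A|^{4-1/9}$ for every prime $p$ and every $A\subseteq\F_p$ with $|A|\le c_0\sqrt p$.
\end{theorem}

\section{Sign rank from small submatrices}\label{sec:criterion}

\subsection{Ingredients and their proofs}

\begin{lemma}[A regular representation]\label{lem:regular}
Let $S\in\{\pm1\}^{N\times N}$ have sign rank $d$, and put $\gamma=8\sqrt{d/N}$. There are vectors $u_x,v_y\in\R^d$ of squared length at most $\gamma$ such that the matrix $M_{xy}=\langle u_x,v_y\rangle$ has the following properties.
\begin{enumerate}
\item $S_{xy}M_{xy}\ge0$ for all $x,y$.
\item Every row and every column has $\ell_2$ norm at most $1$ and $\ell_1$ norm at most $\gamma\|S\|$.
\item $\|M\|_F^2\ge N/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with a matrix of rank $d$ that has the strict signs of $S$. Apply Theorem~\ref{thm:sinkhorn} to the matrix of its squared entries, and multiply row $x$ by $\sqrt{r_x}$ and column $y$ by $\sqrt{s_y}$. The result $M^0$ has the same rank and signs, and all its rows and columns are unit vectors. Thus $\|M^0\|_F^2=N$, and \eqref{eq:schatten} gives $\|M^0\|_*\le\sqrt{dN}=\gamma N/8$.

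Splitting each singular value evenly between the two sides, write $M^0_{xy}=\langle u_x,v_y\rangle$ with
\[
 \sum_x\|u_x\|_2^2=\sum_y\|v_y\|_2^2=\|M^0\|_*\le\gamma N/8.
\]
The sign condition gives
\[
 \sum_{x,y}|M^0_{xy}|=\langle S,M^0\rangle\le\|S\|\,\gamma N/8.
\]
So at most $N/8$ rows have $\|u_x\|_2^2>\gamma$, and at most $N/8$ rows have $\ell_1$ norm above $\gamma\|S\|$. Replace $u_x$ by zero for these rows, and do the same for columns. This erases at most $N/4$ rows and $N/4$ columns. Each has squared length $1$, so the squared Frobenius norm stays at least $N/2$.
\end{proof}

\begin{lemma}[Mass on a small weighted rectangle]\label{lem:mass}
Let $M$ be as in Lemma~\ref{lem:regular}, and let $K$ be a positive integer. Suppose $a,b\in\R^N$ are nonnegative, with $\ell_2$ norms at most $1$ and $\ell_1$ norms at most $\sqrt K$. Then
\[
 \sum_{x,y}a_x|M_{xy}|b_y\le4\gamma\,\Lambda_K(S).
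\]
\end{lemma}

\begin{proof}
First consider any nonnegative $a,b$ with at most $K$ nonzero entries each. Since $|M_{xy}|=S_{xy}\langle u_x,v_y\rangle$,
\begin{align}
 \sum_{x,y}a_x|M_{xy}|b_y
 &=\sum_{i=1}^d\sum_{x,y}\bigl(a_xu_x(i)\bigr)S_{xy}\bigl(b_yv_y(i)\bigr)\notag\\
 &\le\Lambda_K(S)\sum_{i=1}^d\Bigl(\sum_xa_x^2u_x(i)^2\Bigr)^{1/2}\Bigl(\sum_yb_y^2v_y(i)^2\Bigr)^{1/2}\notag\\
 &\le\gamma\,\Lambda_K(S)\,\|a\|_2\|b\|_2.\label{eq:sparse}
\end{align}
The last step is Cauchy--Schwarz in $i$.

Now let $a$ be as in the statement. Sort its entries in decreasing order and cut them into consecutive blocks of size $K$, so that $a=a^{(0)}+a^{(1)}+\cdots$. For $j\ge1$, each entry of $a^{(j)}$ is at most $\|a^{(j-1)}\|_1/K$. Hence $\|a^{(j)}\|_2\le\|a^{(j-1)}\|_1/\sqrt K$, and
\[
 \sum_j\|a^{(j)}\|_2\le\|a\|_2+\|a\|_1/\sqrt K\le2.
\]
Decompose $b$ in the same way, and sum \eqref{eq:sparse} over all pairs of blocks.
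\end{proof}

\subsection{Proof of the refined inequality}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Take $M$ from Lemma~\ref{lem:regular}. The hypothesis on $K$ says that $\sqrt K\ge\gamma\|S\|$. So for any $x,y$, Lemma~\ref{lem:mass} applies to the vectors $a_{x'}=|M_{x'y}|$ and $b_{y'}=|M_{xy'}|$. Using \eqref{eq:schatten} for the first inequality,
\begin{align*}
 \frac{N^2}{4d}\le\tr\bigl((MM^{\mathsf T})^2\bigr)
 &\le\sum_{x,y}|M_{xy}|\sum_{x',y'}|M_{x'y}|\,|M_{x'y'}|\,|M_{xy'}|\\
 &\le N\gamma\|S\|\cdot4\gamma\,\Lambda_K(S)
 =256\,d\,\|S\|\,\Lambda_K(S).
\end{align*}
This gives
\begin{equation}\label{eq:criterion}
 N^2\le1024\,d^2\,\|S\|\,\Lambda_K(S),
\end{equation}
which is the claim.
\end{proof}

\subsection{Application to dispersers of linear rank}

\begin{lemma}[From bias to spectral norm]\label{lem:bias}
Suppose a sign matrix $S$ satisfies $|\sum_{A\times B}S_{xy}|\le\eps|A||B|$ whenever $|A|,|B|\ge K_0$. Then $\Lambda_K(S)\le2\eps^{1/4}K$ for every $K\ge K_0/\eps$.
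\end{lemma}

\begin{proof}
Every rectangle with sides at most $K$ has sum at most $\eps K^2$ in absolute value. This follows from the hypothesis if both sides are at least $K_0$, and from the trivial bound $K_0K$ otherwise. Let $R$ be a submatrix with sides at most $K$. Then
\[
 \|R\|^4\le\tr\bigl((RR^{\mathsf T})^2\bigr)=\sum_{x,y}R_{xy}\sum_{x',y'}R_{x'y}R_{xy'}R_{x'y'}.
\]
For fixed $x,y$, split the inner sum into four rectangles according to the signs $R_{x'y}$ and $R_{xy'}$. This gives $\|R\|^4\le K^2\cdot4\eps K^2$.
\end{proof}

\begin{theorem}\label{thm:disperser}
For all constants $C>0$ and $0<\rho<\delta<1/2$ there is $c>0$ such that the following holds for all large $n$. Let $G$ be a disperser for rate $\rho$ with $\rk G\le Cn$, and let $S=((-1)^{G(x,y)})$.
\begin{enumerate}
\item Every submatrix of $S$ with at least $N^\delta$ rows and $N^\delta$ columns has sign rank at least $N^c$.
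\item If $\|S\|\le N^{1/2+c}$, then $\sr(S)>N^{1/2+c}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\rho'=(\rho+\delta)/2$ and take $\eta$ from Theorem~\ref{thm:upgrade}. Decrease it if necessary so that $\eta\le\delta-\rho'$. By Lemma~\ref{lem:bias},
\[
 \Lambda_K(S)\le2KN^{-\eta/4}\qquad\text{for all }K\ge N^\delta.
\]
Set $c=\eta/25$. By \eqref{eq:forster}, a square submatrix of side $\lceil N^\delta\rceil$ has sign rank at least $N^{\eta/4}/2\ge N^c$. This proves the first part.

For the second part, suppose that both $\|S\|$ and $\sr(S)$ are at most $N^{1/2+c}$. Then \eqref{eq:criterion} applies with $K=\lceil64N^{1/2+3c}\rceil$, and gives
\[
 N^2=O\bigl(N^{1+2c}\cdot N^{1/2+c}\cdot N^{1/2+3c-\eta/4}\bigr)=O\bigl(N^{2-\eta/100}\bigr).
\]
This is false for large $N$.
\end{proof}

\section{Matrices of the form \texorpdfstring{$f(x+y)$}{f(x+y)} over \texorpdfstring{$\F_2^n$}{the Boolean cube}}\label{sec:xor}

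\subsection{Ingredients and their proofs}

\begin{lemma}[Flattening by a quadratic]\label{lem:flatten}
Fix an integer $t\ge1$. Given the truth table of $g:\F_2^n\to\F_2$, one can find in deterministic time $N^{O(t)}$ a polynomial $q$ of degree at most two such that
\[
 \|S_{g+q}\|\le2^tN^{1/2+1/(2t)}.
\]
\end{lemma}

\begin{proof}
Write $q(z)=\sum_{i\le j}c_{ij}z_iz_j$. The characters of $\F_2^n$ diagonalize $S_{g+q}$, with eigenvalues $\sum_z(-1)^{g(z)+q(z)+\xi\cdot z}$. So $\|S_{g+q}\|^{2t}$ is at most
\[
 \Phi(q)=\sum_\xi\Bigl(\sum_z(-1)^{g(z)+q(z)+\xi\cdot z}\Bigr)^{2t}.
\]
Expand the power. Each term is indexed by $\xi$ and by an $n\times2t$ matrix $Z$ over $\F_2$, whose columns are the $2t$ chosen points. As a function of the coefficients, the term is
\[
 \pm(-1)^{\sum_{i\le j}c_{ij}(ZZ^{\mathsf T})_{ij}}.
\]
If the $c_{ij}$ are independent uniform bits, its expectation vanishes unless $ZZ^{\mathsf T}=0$. In that case the rows of $Z$ span a self-orthogonal subspace of $\F_2^{2t}$, which has dimension at most $t$. There are at most $2^{2t^2}$ subspaces of dimension at most $t$, and each allows at most $2^{tn}$ choices for the $n$ rows. Therefore $\E\,\Phi(q)\le2^{2t^2}N^{t+1}$.

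After any coefficients are fixed, the conditional expectation of each of the $N^{2t+1}$ terms is $0$ or $\pm1$, and can be read off from the formula above. Fix the coefficients one at a time so that the conditional expectation of $\Phi$ never increases. The final $q$ has $\Phi(q)\le2^{2t^2}N^{t+1}$. Take $2t$-th roots.
\end{proof}

The next two lemmas are versions of steps in~\cite{Li26}. We prove them in the form we need.

\begin{lemma}[A subset with many good images]\label{lem:subset}
Take the maps of Theorem~\ref{thm:cond} with $\eps=1/64$, and let $|A|\ge2^{\rho n}$. There is a nonempty $A'\subseteq A$ such that, for $X'$ uniform on $A'$,
\[
 \Hin(L_iX')\ge(1/2+\beta)m_0-Q-2
\]
for at least $15Q/16$ indices $i$.
\end{lemma}

\begin{proof}
Let $X$ be uniform on $A$, and put $k=(1/2+\beta)m_0$. Call $i$ \emph{heavy for $x$} if $\Pr[L_iX=L_ix]>2^{1-k}$. A distribution of min-entropy $k$ gives each such value less than half its probability under $L_iX$. So the probability that $i$ is heavy for $X$ is at most twice the distance of $L_iX$ from min-entropy $k$.

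The expected number of heavy indices is therefore at most $Q/32$. By Markov's inequality, at least half the points of $A$ have at most $Q/16$ heavy indices. Among these points, choose a set $A'$ of size at least $2^{-Q-1}|A|$ on which the set of heavy indices is constant. For every index outside that set, each value of $L_iX'$ has probability at most $2^{Q+1}\cdot2^{1-k}$.
\end{proof}

\begin{lemma}[Low-rank terms on the original inputs]\label{lem:lift}
Let $\alpha,\kappa,h,\theta,m,\KK,\mu$ be as in Theorem~\ref{thm:block}. Let $L:\F_2^n\to\KK$ be $\F_2$-linear, and let $X,Y\in\F_2^n$ be independent with $\Hin(LX),\Hin(LY)\ge\alpha m$. If $T:\F_2^n\times\F_2^n\to\F_2$ has $\rk T\le\kappa m$, then
\[
 \Bigl|\E(-1)^{\Tr_{\KK/\F_2}(\mu(L(X+Y))^{2^h-1})+T(X,Y)}\Bigr|\le2^{-\theta m}.
\]
\end{lemma}

\begin{proof}
For each $u$ in the support of $LX$, draw $\phi(u)$ from the distribution of $X$ given $LX=u$. Define $\phi$ arbitrarily elsewhere. Draw $\psi$ from $Y$ in the same way, independently. Let $U,V$ be distributed as $LX,LY$, independent of each other and of $\phi,\psi$. Then $(\phi(U),\psi(V))$ is distributed as $(X,Y)$, and $L(\phi(U)+\psi(V))=U+V$. For fixed $\phi,\psi$, the function $T(\phi(u),\psi(v))$ has rank at most $\kappa m$. Apply Theorem~\ref{thm:block} to it and average over $\phi,\psi$.
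\end{proof}

\subsection{A sumset disperser that withstands low-rank terms}

\begin{theorem}\label{thm:robust}
For all constants $0<\rho<1$ and $\kappa>0$ there is a constant $C$ such that, for all large $n$, there is a function $g:\F_2^n\to\F_2$, computable in time polynomial in $n$, with the following properties.
\begin{enumerate}
\item The matrix $g(x+y)$ has $\F_2$-rank at most $Cn$.
\item For every $T$ with $\rk T\le\kappa n$, the function $g(x+y)+T(x,y)$ is a disperser for rate $\rho$.
\end{enumerate}
\end{theorem}

\begin{construction}{The function $g$}{con:g}
\cpart{Ingredients} The condenser of Theorem~\ref{thm:cond}, the exponents of Theorem~\ref{thm:block}, and the polynomial $\sigma_D$.

\cpart{Parameters} Apply Theorem~\ref{thm:cond} with rate $\rho$ and $\eps=1/64$, obtaining $\beta,Q,m_0$ and $L_1,\dots,L_Q$. Put $D=Q/2$ and $\alpha=1/2+\beta/2$. Fix a constant $\kappa_0$ with $\kappa_0m_0\ge\kappa n$ for all large $n$. For $i=1,\dots,2D-1$ in order, set
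\[
 \kappa_i=\kappa_0+\sum_{1\le j<i}2^{h_j},
\]
and let $h_i,\theta_i$ be given by Theorem~\ref{thm:block} for $(\alpha,\kappa_i)$. Then set
\[
 \theta=\min_i\theta_i,\qquad a=\lceil2D/\theta\rceil,\qquad \ell=\lceil m_0/a\rceil,\qquad m=a\ell.
\]
Let $\LL=\F_{2^\ell}\subseteq\KK=\F_{2^m}$. Pad each $L_i$ with zeros and view it as a map into $\KK$.

\cpart{Input} $z\in\F_2^n$.

\cpart{Steps}
\begin{enumerate}
\item For $i\in[2D-1]$, compute $W_i(z)=\Tr_{\KK/\LL}\bigl((L_iz)^{2^{h_i}-1}\bigr)$.
\item Compute $W(z)=\sigma_D\bigl(W_1(z),\dots,W_{2D-1}(z)\bigr)$.
\end{enumerate}

\cpart{Output} $g(z)=\Tr_{\LL/\F_2}W(z)$.

\cpart{Used only in the analysis} The term $T$. The construction depends on it only through the budget $\kappa_0$.
\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
The numbers $D$, $a$ and $h_i$ are constants, and the fields can be built deterministically in polynomial time~\cite{Sho90}. So $g$ is computable in time polynomial in $n$.

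\smallskip\noindent\emph{Step 1: the rank bound.}
By linearity of $L_i$ and the binomial theorem, $(L_i(x+y))^{2^{h_i}-1}$ has width at most $2^{h_i}$ over $\KK$. Hence $W_i(x+y)$ has width at most $a2^{h_i}$ over $\LL$. In particular,
\begin{equation}\label{eq:blockrank}
 \rk\Tr_{\LL/\F_2}\bigl(\mu W_i(x+y)\bigr)\le2^{h_i}m\qquad\text{for every }\mu\in\LL.
\end{equation}
Expanding $\sigma_D$ shows that $W(x+y)$ has width at most $\prod_i(1+a2^{h_i})$, a constant. So $g(x+y)$ has rank $O(\ell)=O(n)$.

\smallskip\noindent\emph{Step 2: choosing good blocks.}
Fix $T$ with $\rk T\le\kappa n\le\kappa_0m$, and fix sets $A,B$ of size at least $2^{\rho n}$. Apply Lemma~\ref{lem:subset} to each set, and let $X,Y$ be independent and uniform on the resulting subsets. At least $7Q/8-1\ge D$ indices in $[2D-1]$ satisfy the conclusion of that lemma on both sides. Let $I$ consist of $D$ of them. Since $m-m_0<a$, for large $n$ we have
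\[
 \Hin(L_iX),\ \Hin(L_iY)\ge\alpha m\qquad\text{for all }i\in I.
\]

\smallskip\noindent\emph{Step 3: the good blocks are nearly independent of $T$.}
Abbreviate $W_i=W_i(X+Y)$ and $T=T(X,Y)$. For $\mu\in\LL^I$ and $e\in\F_2$, put
\[
 b(\mu,e)=\E(-1)^{\sum_{i\in I}\Tr_{\LL/\F_2}(\mu_iW_i)+eT}.
\]
Suppose $\mu\ne0$, and let $i$ be the largest index with $\mu_i\ne0$. By transitivity of the trace, the $i$-th term of the exponent is $\Tr_{\KK/\F_2}(\mu_i(L_i(X+Y))^{2^{h_i}-1})$. By \eqref{eq:blockrank}, the other terms, including $eT$, have total rank at most $\kappa_im$. Lemma~\ref{lem:lift} therefore gives
\[
 |b(\mu,e)|\le2^{-\theta m}\le2^{-2D\ell}.
\]

\smallskip\noindent\emph{Step 4: forcing both values.}
Choose $\tau\in\F_2$ with $\Pr[T=\tau]\ge1/2$, and let $w\in\LL$ be arbitrary. Apply Fourier inversion on $\LL^I\times\F_2$. The two terms with $\mu=0$ contribute $2^{-D\ell}\Pr[T=\tau]$. By Step~3, the rest contribute at most $2^{-2D\ell}$ in absolute value. So
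\[
 \Pr\bigl[T=\tau\text{ and }W_i=w\text{ for all }i\in I\bigr]\ge2^{-D\ell-1}-2^{-2D\ell}>0.
\]
On this event, Lemma~\ref{lem:majority} gives $g(X+Y)+T=\Tr_{\LL/\F_2}(w^D)+\tau$. Since $D$ is a power of two, the map $w\mapsto w^D$ permutes $\LL$. So this expression takes both values as $w$ varies, and $g(x+y)+T(x,y)$ is nonconstant on $A\times B$.
\end{proof}

\subsection{Final construction and proof of the main theorem}

\begin{construction}{The function $f$}{con:f}
\cpart{Ingredients} Construction~\ref{con:g} and Lemma~\ref{lem:flatten}.

\cpart{Parameters} Given $\delta$, take $g$ and $C$ from Theorem~\ref{thm:robust} with $\rho=\delta/2$ and $\kappa=2$. Next take $c$ from Theorem~\ref{thm:disperser} for the constants $C+2$, $\rho$ and $\delta$. Finally put $t=\lceil1/c\rceil$.

\cpart{Input} The length $n$.

\cpart{Steps}
\begin{enumerate}
\item Compute the truth table of $g$.
\item Run Lemma~\ref{lem:flatten} with parameter $t$ to obtain a quadratic $q$.
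\end{enumerate}

\cpart{Output} A circuit for $f=g+q$.
\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algorithm runs in time $N^{O(t)}$, and the circuit has size polynomial in $n$. Since $q$ has degree at most two, $q(x+y)$ is the sum of a function of $x$, a function of $y$, and a bilinear form. Its rank is thus at most $n+2\le2n$. By Theorem~\ref{thm:robust}, $f(x+y)$ is a disperser for rate $\rho$ and has rank at most $(C+2)n$. By Lemma~\ref{lem:flatten}, for large $n$,
\[
 \|S_f\|\le2^tN^{1/2+c/2}\le N^{1/2+c}.
\]
Both claims now follow from Theorem~\ref{thm:disperser}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
Each character evaluated at $x+y$ is a real matrix of rank one. So the threshold density of $f$ is at least $\sr(S_f)$. The second claim follows from~\cite{PS86}. For the third, the value of a symmetric gate depends on $x$ only through a count that takes at most $n+1$ values, so its matrix has real rank at most $n+1$. After shifting the top threshold slightly to avoid ties, a threshold of $s$ such gates has sign rank at most $s(n+1)+1$.
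\end{proof}

\section{A numerical exponent over prime fields}\label{sec:prime}

Throughout this section $p$ is a large prime, and all implied constants are absolute. For $a\in\F_p$, let $E_a$ be the complex matrix $(e_p(a(x+y)^3))_{x,y\in\F_p}$. Put $K_0=\lfloor c_0\sqrt p\rfloor$, with $c_0$ from Theorem~\ref{thm:energy}.

\subsection{Prerequisite: small submatrices of a cubic phase}

\begin{lemma}\label{lem:cubic}
For $a\ne0$, we have $\|E_a\|\le2\sqrt p$ and $\Lambda_{K_0}(E_a)=O(p^{40/81})$.
\end{lemma}

\begin{proof}
Replacing $y$ by $-y$ turns $E_a$ into a circulant matrix. Its eigenvalues are the sums in Theorem~\ref{thm:weil}, which gives the first bound.

For the second, put $\phi(x)=(x,x^2)$ and $[u,v]=3a(u_1v_2+u_2v_1)$. This is a nondegenerate bilinear form on $\F_p^2$, and
\[
 a(x+y)^3=ax^3+ay^3+[\phi(x),\phi(y)].
\]
The first two terms multiply rows and columns by unimodular numbers, so we may drop them.

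\smallskip\noindent\emph{Step 1: bounded coefficients.}
Let $|A|,|B|\le K_0$ and $|\alpha_x|,|\beta_y|\le1$. Put
\[
 G(x)=\sum_{y\in B}\beta_y\,e_p([\phi(x),\phi(y)]),\qquad \Sigma=\sum_{x\in A}\alpha_xG(x).
\]
Choose unimodular $\omega_x$ with $\omega_xG(x)^3=|G(x)|^3$, and put $H(v)=\sum_{x\in A}\omega_xe_p([\phi(x),v])$. Let $r(v)$ count the triples in $B^3$ with $\phi(y_1)+\phi(y_2)+\phi(y_3)=v$. Then
\[
 \sum_vr(v)=|B|^3,\qquad\sum_vr(v)^2=J(B),\qquad\sum_v|H(v)|^6\le p^2J(A),
\]
where the last bound is by orthogonality of characters. By H\"older's inequality and expansion of $G(x)^3$,
\[
 |\Sigma|^3\le|A|^2\sum_{x\in A}\omega_xG(x)^3\le|A|^2\sum_vr(v)|H(v)|.
\]
Applying H\"older's inequality again, and then Cauchy--Schwarz,
\[
 |\Sigma|^9\le|A|^6|B|^6\sum_vr(v)|H(v)|^3\le p\,(|A||B|)^6\sqrt{J(A)J(B)}.
\]
By Theorem~\ref{thm:energy},
\begin{equation}\label{eq:flatcubic}
 |\Sigma|=O\bigl(p^{1/9}(|A||B|)^{\nu}\bigr),\qquad\nu=\frac{6+35/18}9=\frac{143}{162}.
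\end{equation}

\smallskip\noindent\emph{Step 2: unit vectors.}
Let $\alpha$ be a unit vector with at most $K_0$ nonzero entries, and put $A_s=\{x:|\alpha_x|>s\}$. Then $\alpha=\int_0^\infty\alpha^{(s)}\,ds$, where $\alpha^{(s)}_x=\alpha_x/|\alpha_x|$ on $A_s$ and is zero elsewhere. We have $|A_s|\le\min\{K_0,s^{-2}\}$. Since $\nu>1/2$, splitting the integral at $s=K_0^{-1/2}$ gives
\[
 \int_0^\infty|A_s|^\nu\,ds=O\bigl(K_0^{\nu-1/2}\bigr).
\]
Decompose a second such unit vector $\beta$ in the same way, and integrate \eqref{eq:flatcubic}. This gives
\[
 \Lambda_{K_0}(E_a)=O\bigl(p^{1/9}K_0^{2\nu-1}\bigr)=O\bigl(p^{1/9+31/81}\bigr)=O\bigl(p^{40/81}\bigr).\qedhere
\]
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
The function $\sgn\cos(2\pi z/p)$ equals $1$ on an interval of $(p\pm1)/2$ residues and $-1$ elsewhere. Write it as $\sum_{a\in\F_p}w_ae_p(az)$. Then $|w_0|=1/p$. Summing a geometric series gives $|w_a|=O(1/|a|)$ for $0<|a|<p/2$, so $\sum_a|w_a|=O(\log p)$.

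We have $S=\sum_aw_aE_a$ and $\|w_0E_0\|=1$. Lemma~\ref{lem:cubic} therefore gives
\[
 \|S\|=O(\sqrt p\log p),\qquad\Lambda_{K_0}(S)=O(p^{40/81}\log p).
\]
Put $d_*=\max\{\sr(S),\sqrt p\}$ and $K=\lceil64\,d_*\|S\|^2/p\rceil=O(d_*\log^2p)$. A submatrix with sides at most $K$ is an array of at most $\lceil K/K_0\rceil\times\lceil K/K_0\rceil$ blocks with sides at most $K_0$. Hence
\[
 \Lambda_K(S)\le\lceil K/K_0\rceil\,\Lambda_{K_0}(S)=O\bigl(d_*\,p^{40/81-1/2}\log^3p\bigr).
\]
Substituting in \eqref{eq:criterion} gives $p^2=O(d_*^3\,p^{40/81}\log^4p)$, and so
\[
 d_*=\Omega\bigl(p^{122/243}/\log^{4/3}p\bigr).
\]
Here $122/243=1/2+1/486>0.502$. For large $p$ this bound exceeds $\sqrt p$, so $d_*=\sr(S)$.
\end{proof}

\begin{remark}
The same proof shows that a bound $J(A)=O(|A|^{4-\zeta})$ in Theorem~\ref{thm:energy}, with $0<\zeta\le1$, gives sign rank $p^{1/2+\zeta/54-o(1)}$. Any improvement in that estimate therefore raises the exponent for the same matrix.
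\end{remark}

\end{document}
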